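\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem*{cvc}{Chromatic Vanishing Conjecture}
\newtheorem*{thmintro}{Theorem \ref{thm:main}}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}
\newtheorem{rem}[equation]{Remark}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\oS}{\overline{\mathbb{S}}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\fG}{\mathfrak{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cV}{\mathcal{V}}
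\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\bx}{\mathbf{x}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\pr}{pr}

\title[The failure of chromatic vanishing]{The failure of chromatic vanishing at every proper multiple of the prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Chromatic Vanishing Conjecture predicts that the Morava stabilizer group $\GG_n$ has the same cohomology with coefficients in the Lubin-Tate ring $E_0$ as with coefficients in the Witt vectors. We show that at every prime $p$ it is false at every height $n>p$ divisible by $p$, both integrally and modulo $p$. The failure occurs in a degree bounded linearly in $n$; at $p=2$ it occurs at every even height $n\geq 4$, in degree at most $n+3$. We write down a class using the normal bundle of the locus of height at least $p$. To detect it, we rescale L-T space around a point of that locus until the small subgroups of $\GG_n$ act by translations on a formal group, and then apply Cartier duality.
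\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix a prime $p$ and a height $n$. Let $E$ be the Lubin-Tate spectrum of the Honda formal group over $\FF_{p^n}$, and let $\GG_n$ be the Morava stabilizer group. The homotopy groups of the $K(n)$-local sphere are approached through the spectral sequence
\[
H^s(\GG_n,E_t)\Longrightarrow \pi_{t-s}L_{K(n)}S^0 .
\]
The action of $\GG_n$ on $E_0=\WW[[u_1,\dots,u_{n-1}]]$, where $\WW=W(\FF_{p^n})$, is very complicated, and one would like to know when it can be traded for something simpler. For duality there is a good answer. Beaudry, Goerss, Hopkins and Stojanoska \cite{BGHS} expressed the Spanier-Whitehead dual of $E$ through a dualizing sphere for $\GG_n$, and they linearized that sphere on certain subgroups which are finite modulo the center. Clausen \cite{Clausen} linearized it in general.

For the coefficients themselves, Beaudry, Goerss and Henn \cite[Conjecture 1.1.4]{BGH} proposed that in internal degree zero the complicated part of the action is invisible.

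\begin{cvc}
For all $p$ and $n$ the inclusions of the constants induce isomorphisms
\[
H^*(\GG_n,\FF_{p^n})\longrightarrow H^*(\GG_n,E_0/p),\qquad
H^*(\GG_n,\WW)\longrightarrow H^*(\GG_n,E_0).
\]
\end{cvc}

This is true for $n\leq 2$ at all primes, and it is an essential input to the analysis of chromatic splitting at height $2$; see \cite{BGH} and the references there. Barthel, Schlank, Stapleton and Weinstein \cite{BSSW} proved that the second map is always split injective, with cokernel killed by a power of $p$. Homological forms of the conjecture are studied in \cite{BDM} and \cite{CZ}, where the latter relates them to exotic Picard groups. We know of no counterexample in the literature. We prove that at each prime the conjecture is false for a set of heights of positive density.

\begin{thmintro}
Let $p$ be any prime and let $n>p$ be a multiple of $p$. Then
\[
H^s(\GG_n,\FF_{p^n})\longrightarrow H^s(\GG_n,E_0/p)
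\]
fails to be surjective for some $s\leq (p-1)(n-p+1)+2(p+p^2+\cdots+p^{p-1})$, and $H^*(\GG_n,\WW)\to H^*(\GG_n,E_0)$ is not an isomorphism.
\end{thmintro}

At $p=2$, then, the conjecture fails at every even height beyond the one treated in \cite{BGH}, and it does so in degree at most $n+3$. In particular the passage to bounded torsion in \cite{BSSW} cannot be avoided. The failure does not depend on $p$-torsion in the stabilizer group. For $p\geq 5$ and $n=2p$ the group $\bS\subseteq\GG_n$ of automorphisms of the formal group is an orientable Poincar\'e duality group \cite[\S 4]{BGHS}, so its homological form of the conjecture fails as well. We prove nothing about $n=p$ or about heights prime to $p$.

The proof has two parts. The first is a construction. Inside Lubin-Tate space modulo $p$ sits the locus $Z$ where the height is at least $p$. Its normal sequence has an Euler class $e$, and the Gross-Hopkins formula for the dualizing sheaf shows that $e$ has \emph{negative} internal degree. We raise the internal degree by multiplying with standard classes, and then apply the Greek letter construction of \cite{MRW} to obtain a class $\alpha$ of internal degree zero.

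The second part shows that $\alpha$ does not come from the constants. We choose a point of $Z$ of height exactly $p$ that is fixed by an element $\sigma$ with $\sigma^p=1+p$; this is where we need $p\mid n$. We then magnify the neighborhood of this point while shrinking the group. In the limit the congruence subgroups become an abelian group $\Lambda$, acting by translations on a formal group. Cartier duality turns translations into functions on a polydisc, and a short argument on the Fargues-Fontaine curve shows that these functions have only one common zero. The Nullstellensatz then provides a cycle which pairs nontrivially with $\alpha$ and trivially with every constant class.

Several ingredients have precedents. Testing on a subgroup that is finite modulo the center follows \cite{BGHS}. Section \ref{sec:finite} is an analog at height $p$ of the Hopkins-Miller calculation at height $p-1$; see \cite{Nave}. The action of small subgroups on Lubin-Tate space modulo $p$ was studied by Chai \cite{Chai}, and the recent classifications of its invariant ideals \cite{Ma,OpenAI} are the closest work on that subject; \cite{Ma} also follows the action at valued points by means of Tate vectors. The action of universal covers on deformation spaces is prominent in \cite{CS}, Fourier duality for Banach-Colmez spaces is the subject of \cite{ALB}, and the stratum of coheight one is studied in \cite{BMR}. We do not use the results of these papers, apart from the standard group cohomology recalled in \cite{BGHS}.

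\subsection*{Organization of the paper}
Section \ref{sec:basics} fixes notation and reduces the problem to a quotient of $\bS$ by a central subgroup. Section \ref{sec:class} constructs $\alpha$, and Section \ref{sec:finite} contains the calculation at height $p$. We pass to the limit in Section \ref{sec:rescale} and identify the limiting action in Section \ref{sec:limit}. The detecting cycle is built in Section \ref{sec:duality}, and Section \ref{sec:proof} completes the proof.

\section{Basics on Lubin-Tate space in characteristic $p$}\label{sec:basics}

\begin{notation}
Let $\FF=\FF_{p^n}$ and let $H_n$ be the Honda formal group law, with $[p](w)=w^{p^n}$. Let $\cO_D$ be its endomorphism ring, and put
\[
D=\QQ\otimes\cO_D,\qquad \bS=\cO_D^\times,\qquad \Gamma_i=1+p^i\cO_D .
\]
Let $R=E_0/p=\FF[[u_1,\dots,u_{n-1}]]$, with maximal ideal $\mm$, and let $I_i=(u_1,\dots,u_{i-1})$. We choose the universal deformation $G$ over $R$ so that
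\[
[p](w)=u_1w^p+_G\cdots+_Gu_{n-1}w^{p^{n-1}}+_Gw^{p^n}.
\]
An element $\gamma\in\bS$ gives an automorphism $\gamma$ of $R$ and an isomorphism $\tilde\gamma\colon\gamma_*G\to G$ lifting $\gamma$. We write $\omega=E_2/p$ for the invariant differentials and $\cT$ for the tangent module of $R$. The element $u_i$ defines an invariant section $v_i$ of $\omega^{p^i-1}/I_i$. Cohomology of profinite groups is continuous.
\end{notation}

We use the theorem of Lubin and Tate \cite{LT} in its usual relative form. If $I$ is a nilpotent ideal in an $\FF$-algebra $S$, then a deformation of $H_n$ from $S/I$ to $S$ is induced, by a unique isomorphism, from a unique map $R\to S$ carrying $\mm$ into $I$.

\begin{rem}[{\bf Universal covers}]
Let $S$ be a complete adic $R$-algebra in which $\mm$ is topologically nilpotent. Write $G(S)$ for the group of topologically nilpotent elements, and $\tilde G(S)$ for its inverse limit along $[p]$. This limit is unchanged when $S$ is divided by a closed topologically nilpotent ideal \cite[\S 3.1]{SW}. Thus $\tilde G(S)=\tilde H_n(S)$, and there is a homomorphism
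\[
\pi\colon \tilde H_n(S)\to G(S),\qquad \pi(X_0,X_1,\dots)=\lim_i\,[p^i]_G(X_i).
\]
Suppose the coordinates of $X$ are constants, in a ring over which we have extended scalars. Then
\begin{equation}\label{eq:equiv}
\tilde\gamma(\gamma\,\pi(X))=\pi(\gamma X).
\end{equation}
For a derivation $\partial$, let $\partial[p]$ be the series obtained by differentiating the coefficients of $[p]$. Since $[p]'(w)=0$, we have
\begin{equation}\label{eq:deriv}
\partial\pi(X)=(\partial[p])\big(\pi(p^{-1}X)\big),\qquad
\partial_{u_i}[p](w)\equiv w^{p^i}+\text{higher terms}\pmod{\mm}.
\end{equation}
\end{rem}

The central subgroup $1+p\ZZ_p$ acts trivially on $R$, $\omega$ and $\cT$. Put $\oS=\bS/(1+p\ZZ_p)$, and note that $R=\FF\oplus\mm$ equivariantly.

\begin{lem}\label{lem:reduce}
Suppose $H^s(\oS,\mm)\neq0$. Then $H^*(\GG_n,\FF)\to H^*(\GG_n,R)$ fails to be surjective in some degree at most $s$, and $H^*(\GG_n,\WW)\to H^*(\GG_n,E_0)$ is not an isomorphism.
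\end{lem}

\begin{proof}
We may take $s$ minimal. The Lyndon-Hochschild-Serre spectral sequence for $H^*(\bS,\mm)$ has $E_2^{a,b}=H^a(\oS,\mm)\otimes H^b(1+p\ZZ_p,\FF_p)$. This is zero for $a<s$, so $E_2^{s,0}$ survives. By Galois descent $H^*(\bS,\mm)=\FF\otimes H^*(\GG_n,\mm)$; see \cite[\S 2]{BGH}. Hence $H^s(\GG_n,\mm)\neq 0$. Finally, $E_0/\WW$ is torsion free with reduction $\mm$, so its cohomology cannot vanish either.
\end{proof}

\section{A cohomology class of internal degree zero}\label{sec:class}

From now on $n>p$ is a multiple of $p$, and we set
\[
q=p^p,\qquad r=n-p,\qquad m=(p-1)r,\qquad \nu=\sum_{i=1}^{p-1}(p^i-1).
\]
Let $Z=\Spf R/I_p$. It is smooth of dimension $r$ and codimension $p-1$.

\begin{rem}[{\bf Euler classes}]
Let $0\to\mathcal A\to\mathcal B\to\mathcal C\to0$ be an exact sequence of equivariant finite free modules over a ring $S$, and let $\cV=\Hom(\mathcal C,\mathcal A)$ have rank $d$. The maps $\mathcal C\to\mathcal B$ lifting a scalar form an extension $0\to\cV\to\cV'\to S\to0$. Its Koszul complex
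\[
0\to\det\cV\to{\textstyle\bigwedge^d}\cV'\to\cdots\to\cV'\to S\to0
\]
is exact, and so defines a class of degree $d$ with coefficients in $\det\cV$. This is the \emph{Euler class}. If $\cV$ is an equivariant sum of lines, the Euler class is, up to sign, the product of the components of the class of $\cV'$.
\end{rem}

We apply this to the normal sequence
\begin{equation}\label{eq:normal}
0\to\cT_Z\to\cT|_Z\to\cN\to0 .
\end{equation}
The differentials of $v_1,\dots,v_{p-1}$ give $\det\cN\cong\omega^\nu|_Z$. Gross and Hopkins \cite{GH} proved that the top forms on Lubin-Tate space are equivariantly isomorphic to $\omega^n$ twisted by a power of the reduced norm $\bS\to\ZZ_p^\times$; see also \cite{Str}. Modulo $p$ the twist has order dividing $p-1$, so
\begin{equation}\label{eq:GH}
(\det\cT)^{p-1}\cong\omega^{-n(p-1)}.
\end{equation}
Since $\det\Hom(\cN,\cT_Z)=(\det\cT)^{p-1}\otimes(\det\cN)^{-(n-1)}$, the Euler class of \eqref{eq:normal} is a class
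\[
e\in H^m\big(\oS,\ \omega^{-n(p-1)-(n-1)\nu}|_Z\big).
\]

Next we need a class of positive internal degree. Over $Z$ the law $G$ is additive modulo terms of degree $q$. Hence the span of $w$ and $w^p$ modulo $w^{p+1}$ is stable under $\bS$, and $1+p\ZZ_p$ acts trivially on it. Tensoring with $\omega^{-1}$ gives an extension $0\to\omega^{p-1}\to\cW\to R/I_p\to0$ on $Z$. Contraction with $\cW\to R/I_p$, followed by multiplication with $\omega^{p-1}\subseteq\cW$, gives the middle map of an exact sequence
\[
0\to\omega^{p(p-1)}|_Z\to\Sym^{p-1}\cW\otimes\omega^{p-1}\to\Sym^{p-1}\cW\to R/I_p\to0 .
\]
Let $b\in H^2(\oS,\omega^{p(p-1)}|_Z)$ be its class.

Finally, multiplication by $v_i$ gives short exact sequences
\[
0\to\omega^{a-(p^i-1)}/I_i\to\omega^a/I_i\to\omega^a/I_{i+1}\to0 .
\]
Composing the connecting maps for $i=p-1,\dots,1$, we obtain
\[
\delta\colon H^s(\oS,\omega^\nu|_Z)\longrightarrow H^{s+p-1}(\oS,R).
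\]

The integer $\mu=\nu+p-1=p+p^2+\cdots+p^{p-1}$ is divisible by $p(p-1)$. Hence there are integers $M,J\geq0$ with
\[
M(q-1)+Jp(p-1)=n\mu .
\]
Subtracting $\mu+1=(q-1)/(p-1)$ from $J$ and adding $p$ to $M$ preserves this equation, so we may take $J\leq\mu$. Then $v_p^Mb^Je$ has coefficients in $\omega^\nu|_Z$.

\begin{defn}\label{def:alpha}
Let $\alpha=\delta(v_p^M\,b^J\,e)\in H^{(p-1)(n-p+1)+2J}(\oS,R)$.
\end{defn}

\section{Restricting to a finite subgroup at height $p$}\label{sec:finite}

Let $L=\QQ_p(\sigma)$, where $\sigma^p=1+p$. The element $\sigma-1$ satisfies an Eisenstein equation. Thus $L$ is totally ramified of degree $p$, with integers $\cO_L=\ZZ_p[\sigma]$. Let $P$ be the cyclic group of order $p$ generated by $\sigma$ modulo $1+p\ZZ_p$. Note that $\cO_L/p=\FF_p[P]$.

Write $H=H_p$, with universal deformation $G_0$ over $R_0=\FF_q[[u_1,\dots,u_{p-1}]]$. The objects $\mm_0$, $\cT_0$, $\pi_0$ and $\delta_0$ are defined as before, at height $p$. Fix any embedding of $\cO_L$ in the endomorphism ring of $H$. Then $\sigma(w)=w+aw^p+\cdots$ with $a\neq0$.

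\begin{lem}\label{lem:finite}
The group $P$ acts on $R_0$ with the following properties.
\begin{enumerate}
\item The line bundle $\det\cT_0$ has an invariant generator, and so does the $p$th power of any equivariant line bundle.
\item At the closed point, $b$ is a periodicity class in $H^2(P,\FF_q)$.
\item The map $\delta_0$, followed by restriction to the closed point, is an injection
\[
H^s(P,\omega^\nu/\mm_0)\longrightarrow H^{s+p-1}(P,\FF_q)\qquad\text{for all } s\geq0.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $u$ be the standard generator of $\omega^{-1}$, so $v_p=u^{1-q}$. Recall that $\eta_R(v_{i+1})\equiv v_{i+1}+v_it_1^{p^i}-v_i^pt_1$ modulo $(p,v_1,\dots,v_{i-1})$; see \cite[\S 4.3]{Rav}. Since $a\neq0$, this shows that $\sigma-1$ acts on the basis $u,uu_{p-1},\dots,uu_1$ of $\omega^{-1}/\mm_0^2$ by a strictly triangular matrix with nonzero entries next to the diagonal. It is therefore a single Jordan block, and the $p$ elements $x_i=\sigma^iu$ are a basis of this quotient. So $R_0$ is the completion, at the point $x_0=\cdots=x_{p-1}$, of the ring $S$ of Laurent polynomials of degree zero in the $x_i$.

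The form $\bigwedge_{i\geq1}d\log(x_i/x_0)$ is invariant. If $s$ generates an equivariant line bundle, then $\prod_i\sigma^is$ is an invariant generator of its $p$th power. This proves (1). For (2), $P$ acts nontrivially on the fiber of $\cW$, so the fiber of $\Sym^{p-1}\cW$ is a free $\FF_q[P]$-module.

For (3), note that $P$ permutes the monomials in $S$ and fixes only $1$. Hence $\hat H^*(P,S)=\hat H^*(P,\FF_q)$. Completion is a flat base change over $S^P$, so $\hat H^*(P,\mm_0)=0$. In particular, restriction to the closed point is an isomorphism on $\hat H^*(P,R_0)$, and every invariant element of $\mm_0$ is a trace.

As in \cite{MRW}, $\delta_0$ is the composite of the map induced by the inclusion of the socle
\[
\omega^\nu/\mm_0\longrightarrow R_0/(v_1^\infty,\dots,v_{p-1}^\infty)
\]
with the connecting maps of the chromatic resolution. By local duality and (1), the target is the continuous dual of $R_0=\FF_q\oplus\mm_0$. So the socle is an equivariant summand. The norm of $u_i$ is a trace and acts invertibly on $v_i^{-1}R_0/(v_1^\infty,\dots,v_{i-1}^\infty)$. That module therefore has no Tate cohomology, and the connecting maps are isomorphisms on Tate cohomology. Since $P$ acts trivially on $\omega^\nu/\mm_0$, its cohomology injects into its Tate cohomology, and (3) follows.
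\end{proof}

\section{Rescaling the action of the stabilizer group}\label{sec:rescale}

We first choose a point. Since $n/p\geq2$, there is a one-dimensional formal $\cO_L$-module over $\overline{\FF}_p[[\varpi]]$ whose special fiber has $\cO_L$-height $n/p$ and whose generic fiber has $\cO_L$-height $1$; see \cite{Dri} or \cite{GH}. The underlying formal groups have heights $n$ and $p$. Identifying the special fiber with $H_n$ embeds $\cO_L$ in $\cO_D$, and hence $P$ in $\oS$.

Let $K$ be the completed algebraic closure of $\overline{\FF}_p((\varpi))$, with valuation $v$. Our formal module is classified by a point $\bx\in Z(\cO_K)$ which is fixed by $\sigma$ and has $u_p(\bx)\neq0$. Put $z_l=u_l-u_l(\bx)$. Then $\bS$ acts $\cO_K$-linearly on $\cO_K[[u]]=\cO_K[[z]]$.

\begin{lem}\label{lem:estimate}
For each $s$ there is an $\epsilon>0$ with the following property. For all large $i$ and all $\gamma\in\Gamma_i$, the coefficients of $\gamma(z_l)-z_l$ and of $\tilde\gamma(w)-w$, in degrees less than $s$ in $z$ and in $w$, have valuation at least $\epsilon q^i$.
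\end{lem}

\begin{proof}
This is Drinfeld's rigidity argument. In $S=\cO_K[z]/(z)^s$ define
\[
J_0=(\varpi,z),\qquad J_{i+1}=(z)J_i+J_i^{[q]},
\]
where $J^{[q]}$ is generated by the $q$th powers of elements of $J$. Modulo $(z)$ the series $[p]_G$ is a series in $w^q$, so it carries $J_i$ into $J_{i+1}$. By induction $J_s\subseteq(\varpi)$ and $J_{s+i}\subseteq\sum_{a\leq i}(z)^a\varpi^{q^{i-a}}$. Hence $J_i\subseteq(\varpi^{q^{i-2s}})$ for $i\geq2s$.

Write $\gamma=1+p^i\lambda$. The series $\lambda(w)$ is an endomorphism of $G$ modulo $J_0$, so $[p^i]_G\circ\lambda$ is an endomorphism modulo $J_i$. Thus $w+_G[p^i]_G(\lambda(w))$ is an automorphism of $G$ over $S/J_i$ which lifts $\gamma$. By the Lubin-Tate theorem, $\gamma$ fixes the map $R\to S/J_i$, and $\tilde\gamma$ reduces to this automorphism. The automorphism is congruent to $w$ modulo $w^{p^i}$.
\end{proof}

\begin{rem}[{\bf The limit ring}]
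Fix a nonprincipal ultrafilter on the integers $j>n^2+1$. For a sequence $a=(a_j)$ in $K$ with $q^{-j}v(a_j)$ bounded below, let $v^*(a)$ be the limit of $q^{-j}v(a_j)$ along the ultrafilter. Modulo the sequences with $v^*=\infty$ we obtain a complete valued field. Let $\cO$ be its valuation ring. There are two embeddings, and they must be kept apart.
\begin{itemize}
\item The constant sequences give $K\subseteq\cO$. Every nonzero constant is a unit.
\item The map $\varphi\colon\cO_K\to\cO$, $\varphi(a)=(a^{q^j})_j$, preserves valuations and is $\FF_q$-linear.
\end{itemize}
Put $A=\cO[[z]]$. Passing to the limit in each coefficient gives a ring homomorphism $\lim\colon\prod_j\cO_K[[z]]\to A$. We regard $A$ as an $R$-algebra through the constants $K[[z]]\subseteq A$.

Observe that $\lim$ commutes with substitution into power series over $\cO_K$, provided the constant terms of the substituted series have $v^*>0$. Indeed, the tails are then uniformly small.
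\end{rem}

Let $P$ act on $\cO_D$ by conjugation. Fix a free $\ZZ[P]$-module $\Lambda$ of finite rank and an equivariant map $\Lambda\to\cO_D$ whose image spans $D$. We use the same letter for $\lambda\in\Lambda$ and its image. The formula $\lambda\mapsto1+p^j\lambda$ defines equivariant homomorphisms $\Lambda\to\Gamma_j/\Gamma_{2j}$.

By Lemma \ref{lem:estimate}, the sequence $(1+p^j\lambda)_j$ has a limit, which is a continuous automorphism $\lambda$ of $A$ together with an isomorphism $\tilde\lambda\colon\lambda_*G\to G$. Every coefficient of $\lambda(z_l)-z_l$ and of $\tilde\lambda(w)-w$ has $v^*>0$. A sequence $\gamma_j\in\Gamma_{i(j)}$ with $i(j)-j\to\infty$ has the identity as its limit. Together with $\sigma$, which fixes $\bx$, we therefore obtain an action of the discrete group $\Lambda\rtimes P$ on $A$.

Call an equivariant module \emph{standard} if it is finite free over some $R/I_i$ with $i\leq p$, and is built from $\cT$, $\omega$ and $\cW$ by tensor operations, reduction, and passage to equivariant submodules and quotients that split as modules. All the modules in Section \ref{sec:class} are standard. The estimate of Lemma \ref{lem:estimate} holds for the matrices by which $\Gamma_i$ acts on a standard module $\cF$. Hence $\Lambda\rtimes P$ acts on $\cF_A=\cF\otimes_RA$.

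\begin{prop}\label{prop:compare}
For standard modules $\cF$ there are natural maps
\[
H^*(\oS,\cF)\longrightarrow H^*(\Lambda\rtimes P,\cF_A).
\]
They are the evident maps in degree zero, and they commute with the connecting homomorphisms of short exact sequences which remain exact over $A$. For $\cF=R$ they carry the image of $H^*(\oS,\FF)$ into the image of $H^*(\Lambda\rtimes P,\cO)$.
\end{prop}

\begin{proof}
Let $\Pi_j=\Gamma_j\rtimes P$, which maps to $\oS$. Choose a projective resolution $Q_j$ of $\FF_p$ over $\FF_p[[\Pi_j]]$, and a free resolution $Q$ of $\FF_p$ over $\FF_p[\Lambda\rtimes P]$. For $j\leq i\leq2j$, the coinvariants $(Q_j)_{\Gamma_i}$ form a complex of $\Lambda\rtimes P$-modules with homology $H_*(\Gamma_i,\FF_p)$. This homology vanishes above degree $n^2$, and $\Gamma_{i+1}\subseteq\Gamma_i$ induces zero on it in positive degrees \cite[\S 3]{BGHS}.

Consider $n^2$ composable maps between complexes with homology in degrees $1,\dots,n^2$. If each is zero on homology, their composite is zero in the derived category. So for $i(j)=2j-n^2$, the map $(Q_j)_{\Gamma_{2j}}\to(Q_j)_{\Gamma_{i(j)}}$ factors through $H_0=\FF_p$ in the derived category. We may therefore choose a chain map $Q\to(Q_j)_{\Gamma_{i(j)}}$ inducing the identity on $H_0$.

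These choices give chain maps, natural in $\cF$,
\[
\prod_j\Hom_{\Pi_j}(Q_j,\cF)\longrightarrow
\Hom_{\Lambda\rtimes P}\Big(Q,\prod_j\cF_{\Gamma_{i(j)}}\Big)
\xrightarrow{\ \lim\ }\Hom_{\Lambda\rtimes P}(Q,\cF_A).
\]
The last map is well defined because $i(j)-j\to\infty$. Now pass to cohomology and precompose with the restrictions from $\oS$ to the $\Pi_j$. Naturality at the chain level gives the compatibility with connecting maps. The same construction applies to the trivial module $\FF$, with target $\FF\subseteq\cO$, and this gives the last claim.
\end{proof}

The class $\alpha$ is obtained from $1\in H^0$ by a sequence of module maps and connecting homomorphisms, and the exact sequences involved remain exact over $A$. Its image $\alpha_A\in H^*(\Lambda\rtimes P,A)$ is therefore given by the same construction, carried out over $A$.

\section{Analyzing the limiting action}\label{sec:limit}

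Let $\Xi$ be the kernel of $\pi_\bx\colon\tilde H_n(\cO_K)\to G_\bx(\cO_K)$. This is the Tate module of the torsion points of $G_\bx$. It has rank $r$ over $\ZZ_p$ and is free over $\cO_L$.

Over the strictly henselian ring $K[[z]]/I_p$ the law $G$ has height exactly $p$, so we can choose an isomorphism $\iota\colon G\to H$ there. Specializing at $\bx$ embeds $\cO_L$ in the endomorphisms of $H$; this is the embedding to which we apply Section \ref{sec:finite}. By the Lubin-Tate theorem, $\iota$ extends to an isomorphism $G\to\pr^*G_0$ for a unique map $\pr\colon\Spf K[[z]]\to\Spf R_0$. The image of $\mm_0$ generates $I_p$. For $X\in\Xi$ the series $\pi(X)$ vanishes at $\bx$, so we can form the Serre-Tate coordinate
\[
s(X)=\iota(\pi(X))\in G_0(K[[z]]).
\]

\begin{lem}\label{lem:ST}
The pair $(\pr,s)$ identifies $\Spf K[[z]]$ with the formal scheme $\Hom(\Xi,G_0)$ over $R_0\hat\otimes K$. The group $P$ acts through its actions on $\Xi$ and on $(R_0,G_0)$.
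\end{lem}

\begin{proof}
Both sides are smooth of dimension $n-1$, so it suffices to show that the map is injective on tangent vectors. Suppose $\partial\neq0$ is in the kernel. Then $\partial$ is tangent to $Z$, and we may scale it so that $\partial=\sum_{i\geq p}a_i\partial_{u_i}$ with $\min v(a_i)=0$.

On $Z$ write $[p](w)=f(w^q)$. At $\bx$ the series $f$ has Weierstrass degree $p^r$, and its $p^r$ distinct zeros are the $q$th powers of the $p$-torsion points. By \eqref{eq:deriv}, $\partial f$ vanishes at all of them, so $f$ divides $\partial f$ in $\cO_K[[w]]$. But \eqref{eq:deriv} also shows that $\partial f$ has order less than $p^r$ modulo the maximal ideal of $\cO_K$. This is a contradiction. The statement about $P$ follows from \eqref{eq:equiv}.
\end{proof}

Put $\fG=\Hom(\Xi,H)\cong H^r$, a formal group over $\FF_q$ with an action of $P$. Lemma \ref{lem:ST} identifies $\Spf A/I_p$ with $\fG_\cO$. Since $\cO_K$ and $\cO$ are perfect, a point of $H$ over either ring is the same as a point of $\tilde H$.

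\begin{lem}\label{lem:ell}
There is a nonzero homomorphism $\ell\colon\tilde H_n\to\tilde H$ of perfectoid groups over $K$ such that, for every $Y\in\tilde H_n(\cO_K)$,
\[
\iota_\bx\big((\pi_\bx(p^jY))_j\big)=\varphi(\ell(Y))\quad\text{in }\cO .
\]
\end{lem}

\begin{proof}
Let $\iota_N$ be the truncation of $\iota_\bx$ at degree $N$. Choose $B_N\geq0$ so that its coefficients have valuation at least $-B_N$. For $N\leq N'$ consider the series
\[
\iota_{N'}(w)-\iota_N(w),\qquad \iota_N([p]w)-\iota_N(w)^q,\qquad
\iota_N(w+_Gw')-\big(\iota_N(w)+_H\iota_N(w')\big).
\]
Each has order greater than $N$, and its coefficients in degree $d$ have valuation at least $-dB_{N'}$. If $w$ and $w'$ have valuation at least $V\geq2B_{N'}$, the values of these series therefore have valuation at least $(N+1)V/2$.

We have $v([p^j]w)\geq q^jv(w)$ for $G_\bx$. Let $N_j$ increase to infinity so slowly that $B_{N_{j+1}}=o(q^j)$. The estimates then show that
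\[
\ell_0(w)=\lim_j\ \iota_{N_j}([p^j]w)^{1/q^j}
\]
converges uniformly on each closed subdisc of the perfectoid open disc, and that it is a homomorphism from $G_\bx$ to $H$. It is nonzero: for small $w\neq0$ we have $v([p]w)=qv(w)+v(u_p(\bx))$, so $q^{-j}v([p^j]w)$ is bounded.

For fixed $N$, the same estimates show that the sequence $\iota_N([p^j]w)-\ell_0(w)^{q^j}$ has $v^*\geq(N+1)v(w)/2$. Letting $N$ go to infinity, we see that $\ell=\ell_0\circ\pi_\bx$ has the required property.
\end{proof}

Define a homomorphism $\psi\colon\Lambda\to\tilde\fG(\cO_K)$ by $\psi(\lambda)(X)=\ell(\lambda X)$.

\begin{prop}\label{prop:translate}
Identify $\Spf A$ with $\Hom(\Xi,G_0)$ over $R_0\hat\otimes\cO$. Then $\Lambda$ acts trivially on $R_0$ and on $G_0$, and $\lambda\in\Lambda$ acts on $\Spf A$ as translation by $\pi_0(\varphi\psi(\lambda))$.
\end{prop}

\begin{proof}
Over the domain $A/I_p$, the composite $\iota\circ\tilde\lambda\circ(\lambda_*\iota)^{-1}$ is an automorphism of $H$. It commutes with $w^q$, so its coefficients lie in $\FF_q$. It is congruent to the identity modulo the maximal ideal, so it is the identity. By the uniqueness in the Lubin-Tate theorem, $\lambda$ fixes $\pr$, and $\iota\circ\tilde\lambda=\lambda_*\iota$ over all of $A$.

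Now \eqref{eq:equiv} gives
\[
\lambda\,s(X)=\iota\big(\lim\pi((1+p^j\lambda)X)\big)=s(X)+_{G_0}\iota\big(\lim\pi(p^j\lambda X)\big).
\]
The last term has the compatible $p$-power roots $\iota(\lim\pi(p^{j-i}\lambda X))$, and these are topologically nilpotent. So it comes from an element of $\tilde G_0(A)$. Reduction modulo $(z)$ identifies this group with $\tilde H(\cO)$, and by Lemma \ref{lem:ell} the element is $\varphi(\ell(\lambda X))$.
\end{proof}

In particular $\psi$ is $P$-equivariant. We next show that there are many translations.

\begin{rem}[{\bf The Fargues-Fontaine curve}]\label{rem:FF}
Let $K'\supseteq K$ be complete and algebraically closed. We use the following facts about the curve over $K'$.
\begin{enumerate}
\item Every vector bundle is a sum of the stable bundles $\cO(d/h)$, of rank $h$ and degree $d$. We have $H^0(\cO)=\QQ_p$, and bundles of negative slope have no sections \cite[Chapter 8]{FF}.
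\item The universal cover $\tilde H_h$ is the sheaf of sections of $\cO(1/h)$; see \cite[Theorem A]{SW} and \cite[\S II.2]{FS}. The action of $D$ on $\cO(1/n)$ identifies $D\otimes\cO$ with its sheaf of endomorphisms.
\item Every homomorphism of sheaves of $\QQ_p$-vector spaces $\tilde H_h\to\tilde H_{h'}$ over $K'$ comes from a map of bundles \cite[Th\'eor\`eme 1.2]{LB}.
\end{enumerate}
In this remark and the next proof only, $\cO$ denotes the structure sheaf of the curve.
\end{rem}

\begin{lem}\label{lem:generate}
A homomorphism $\chi\colon\tilde\fG\to\tilde\mu_{p^\infty}$ over $K'$ which kills $\psi(\Lambda)$ is trivial.
\end{lem}

\begin{proof}
Choose a basis $X_1,\dots,X_r$ of $\Xi$. Then $\chi$ is a collection of maps $\chi_l\colon\cO(1/p)\to\cO(1)$, and
\[
\sum_l\chi_l\,\ell(\lambda X_l)=0\qquad\text{for all }\lambda\in\Lambda .
\]
The sections $X_l$ of $\cO(1/n)$ generate a subsheaf of rank at most $r<n$. By stability it has degree at most $0$. Being generated by sections, it is trivial. Since the $X_l$ are independent over $\QQ_p$, it has rank $r$, and so they are independent over the function field.

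The image of $\Lambda$ spans all endomorphisms of the generic fiber of $\cO(1/n)$. It follows that $\chi_l\ell=0$ for each $l$. The image of $\ell$ is a nonzero quotient of $\cO(1/n)$, so it has positive degree. By the stability of $\cO(1/p)$ it must have rank $p$. Hence $\chi_l=0$.
\end{proof}

\section{Duality for groups of translations}\label{sec:duality}

Let $T=T_p\fG$ be the kernel of $\tilde\fG\to\fG$. This affine group scheme is Cartier dual to the dual $p$-divisible group $\fG^\vee$, which is a formal group of dimension $m$. Its distribution algebra is therefore $\FF_q[[y_1,\dots,y_m]]$, and $H^*(T,\FF_q)$ is an exterior algebra on the $m$-dimensional space $\Hom(T,\GG_a)$.

The $\FF_p[P]$-module $\Xi/p$ is free, and hence so is the cotangent space of $\fG^\vee$ over $\FF_q[P]$. We may therefore choose the coordinates $y_l$ so that \emph{$P$ permutes them freely}.

The $q$-power Frobenius is $p$ on $H$, and so it is $p^{p-1}$ on the dual of $H$. Hence, for $k\in\ZZ$, the subgroup $p^{k(p-1)}T\subseteq\tilde\fG$ has distribution algebra $\FF_q[[y_1^{q^k},\dots,y_m^{q^k}]]$.

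Modulo any nonzero element of $\cO_K$, a point of $\tilde\fG(\cO_K)$ lies in one of these subgroups. Translation by the point is therefore a distribution $1+g$, where $g$ lies in the completed ring $\cO_K[[y^{1/p^\infty}]]$. Evaluating $1+g$ at a nonzero point of the open polydisc over $K'$ defines a nontrivial homomorphism $\tilde\fG\to\tilde\mu_{p^\infty}$.

Choose a $\ZZ$-basis $\{\lambda_i\}$ of $\Lambda$ which is permuted by $P$, and let $1+g_i$ be the distribution of $\psi(\lambda_i)$. Lemma \ref{lem:generate} says that \emph{the origin is the only common zero of the $g_i$}.

\begin{lem}\label{lem:null}
There are $c,t\in\cO_K\setminus\{0\}$ with $c^m\notin(t)$, and an integer $k\geq0$, with the following properties. The group $T'=p^{-k(p-1)}T$ contains $\psi(\Lambda)$ modulo $t$. In the ring $(\cO_K/t)[[y^{1/q^k}]]$ there are relations
\begin{equation}\label{eq:null}
c\,y_l=\sum_ib_{li}\,g_i+\sum_{l'}a_{ll'}\,y_{l'}\qquad(1\leq l\leq m),
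\end{equation}
where each $b_{li}$ has constant term zero and each $a_{ll'}$ lies in $(y_1,\dots,y_m)$.
\end{lem}

\begin{proof}
We first prove this with the $y_l$ replaced by $y_l^N$, for $N$ a large power of $q$. Put $\eta=\varpi^{m(m+1)+1}$. Let $U_l$ be the affinoid perfectoid space on which $|y_{l'}|\leq|\varpi|$ for all $l'$ and $|y_l|\geq|\eta|$. The $g_i$ have no common zero on $U_l$, so we can write $1=\sum_i\beta_ig_i$ there. Choose $C\in|K^\times|$, with $C\geq1$, bounding the norms of all the $\beta_i$ for all $l$.

Expand $\beta_i$ in monomials $y^\kappa$ and write $\beta_i=\beta_i'+\beta_i''$, where $\beta_i''$ collects the terms with $\kappa_l\leq-N$. Then
\[
y_l^N-\sum_i(y_l^N\beta_i')\,g_i=\sum_i(y_l^N\beta_i'')\,g_i .
\]
The series $y_l^N\beta'_i$ has nonnegative exponents and no constant term. Its coefficient at $y^\kappa$ has absolute value at most $C|\varpi|^{-|\kappa|}$, where $|\kappa|$ is the total degree. The series $y_l^N\beta_i''$ has nonpositive exponents in $y_l$, so it attains its norm where $|y_l|=|\eta|$. That norm is at most $C|\eta|^N$. Thus the coefficient at $y^\kappa$ of either side of the equation is at most $C|\eta|^N|\varpi|^{-|\kappa|}$.

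Every monomial with nonnegative exponents and $|\kappa|\geq(m+1)N$ lies in $(y_1^N,\dots,y_m^N)^2$. Discard these monomials, and multiply by an element $c$ with $|c|=C^{-1}|\varpi|^{(m+1)N}$. The series $y_l^N\beta_i'$ become integral, and the right side becomes divisible by $t=\eta^N$. Modulo $t$ only finitely many terms remain, so the exponents have bounded denominators. This gives the relations. Since $C$ does not depend on $N$, we have $|c|^m>|t|$ for large $N$.

We have now proved the lemma for a subgroup $p^aT$ in place of $T$. Multiplying by $p^{-a}$ gives it for $T$, with $p^{-a}\psi$ in place of $\psi$. But $p$ acts on the coordinates of a point of $\tilde\fG$ as the $q$th power, and everything other than $\psi$ is defined over $\FF_q$. Applying the automorphism $x\mapsto x^{q^a}$ of $\cO_K$ gives the lemma for $T$ and $\psi$.
\end{proof}

We now extend scalars along $\varphi$, and continue to write $c$ and $t$ for their images in $\cO$. On $\Spf A/I_p=\fG_\cO$, the two ends of the normal sequence \eqref{eq:normal} are the constant bundles $\Lie\fG$ and $\cT_0/\mm_0$. The group $\Lambda$ acts trivially on these vector spaces, and $P$ acts trivially on their determinants. Choosing constant generators for the determinants, we regard the Euler class of \eqref{eq:normal} as a class $\bar e\in H^m(\Lambda\rtimes P,A/I_p)$.

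\begin{prop}\label{prop:theta}
There are homomorphisms
\[
\Theta\colon H^s(\Lambda\rtimes P,A/I_p)\longrightarrow H^{s-m}(P,\cO/t),
\]
linear over $H^*(P,\FF_q)$ up to sign, with the following properties.
\begin{enumerate}
\item $\Theta$ vanishes on the image of $H^*(\Lambda\rtimes P,\cO)$.
\item If $f\in A/I_p$ is invariant, then $\Theta(f\bar e)$ is a unit multiple of $c^mf(0)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\cM$ be the ring of functions on $T'$ over $\cO/t$. It is a module over the distribution algebra $B=(\cO/t)[[y^{1/q^k}]]$, and $\Lambda\times T$ acts on it by translations. It has no higher $T$-cohomology. Its invariants $\cM^T$ are the functions on $T'/T\subseteq\fG$, and these form an equivariant quotient of $A/I_p$.

Let $\mathcal K$ be the Koszul resolution of the trivial module over $\FF_q[\Lambda]\otimes\FF_q[[y]]$. It has exterior generators $\varepsilon_i$ and $\zeta_l$, with $d\varepsilon_i=\lambda_i-1$ and $d\zeta_l=y_l$. The group $P$ acts on $\mathcal K$ by permuting the generators. The hypercohomology of $P$ with coefficients in $\Hom(\mathcal K,\cM)$ is $H^*(\Lambda\rtimes P,\cM^T)$.

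After extending scalars to $B$ we have $d\varepsilon_i=g_i$. So by \eqref{eq:null} the elements
\[
\theta_l=c\,\zeta_l-\sum_{l'}a_{ll'}\zeta_{l'}-\sum_ib_{li}\varepsilon_i
\]
are cycles. We choose \eqref{eq:null} for one $l$ in each $P$-orbit, and obtain the other relations by applying $P$. Then $P$ permutes the $\theta_l$. The permutations are even if $p$ is odd, and signs do not matter if $p=2$. Hence $\theta=\theta_1\cdots\theta_m$ is a $P$-invariant cycle. Evaluating a cochain on $\theta$, and then evaluating the resulting function at $0\in T'$, gives a $P$-equivariant chain map
\[
\Hom(\mathcal K,\cM)\longrightarrow(\cO/t)[-m].
\]
This defines $\Theta$.

A class from $H^*(\Lambda\rtimes P,\cO)$ comes from the subcomplex of cochains which take constant values and vanish on all monomials involving a $\zeta_l$. The coefficient in $\theta$ of a monomial in the $\varepsilon_i$ alone is an $m\times m$ minor of $(b_{li})$. Since $m>0$, this minor has constant term zero, so it kills the constant functions. This proves (1).

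For (2) we identify $\bar e$. A point $X$ of $T'$ gives a section $\pi_0(X)$ of $\Hom(\Xi,G_0)$ over $R_0$. The derivative of this section at the closed point splits the pullback of \eqref{eq:normal} to $T'$. By Proposition \ref{prop:translate} the splitting is $\Lambda\rtimes P$-equivariant. Translation by $X\in T$ changes it by the derivative of $\pi_0(X)$. Thus on $T'/T$ the normal sequence is obtained by descent from an extension of representations of $T\rtimes P$. As an extension of representations of $T$, it is classified by a homomorphism
\[
T\longrightarrow\Hom(\cT_0/\mm_0,\Lie\fG).
\]
By \eqref{eq:deriv}, on each of the $r$ factors $T_pH$ the components of this homomorphism are functions on $H[p]$ with leading terms $w^{p},\dots,w^{p^{p-1}}$. These $m$ functions are linearly independent, so they form a basis of $\Hom(T,\GG_a)$. The Euler class of the extension is their product, which generates $H^m(T,\FF_q)$.

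Since $\Theta(f\bar e)$ lies in $H^0(P,\cO/t)$, we may compute it after forgetting the action of $P$. Up to a unit, $f\bar e$ is then represented by the cochain which sends $\zeta_1\cdots\zeta_m$ to $f$ and all other monomials to zero. Its value on $\theta$ is $\det(c\cdot\mathrm{id}-a)f$. The $y_l$ kill $f\in\cM^T$, so this value is $c^mf$. This proves (2).
\end{proof}

\section{The failure of chromatic vanishing}\label{sec:proof}

\begin{prop}\label{prop:detect}
The class $\alpha$ is not in the image of $H^*(\oS,\FF)\to H^*(\oS,R)$.
\end{prop}

\begin{proof}
We compute $\alpha_A$. By Proposition \ref{prop:translate}, the projection $\pr\colon\Spf A\to\Spf R_0$ is equivariant, with $\Lambda$ acting trivially on the target. The line bundle $\omega$, the sections $v_i$ for $i\leq p$, and the extension $\cW$ depend only on the formal group. They are therefore pulled back along $\pr$.

The relative tangent sequence
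\begin{equation}\label{eq:rel}
0\to\Hom(\Xi,\omega^{-1})\to\cT_A\to\pr^*\cT_0\to0
\end{equation}
restricts to the normal sequence \eqref{eq:normal} modulo $I_p$. The line bundles $\det\cT_A$ and $\omega^{n(p-1)}$, and the line bundle in which the Euler class of \eqref{eq:rel} takes values, are pulled back from products of powers of $\det\cT_0$ and $\omega^p$. Here we use that $p$ divides both $r$ and $n$. By Lemma \ref{lem:finite}(1), all three have invariant generators pulled back from $R_0$.

In terms of these generators, the Euler class of \eqref{eq:rel} is a class $\hat e\in H^m(\Lambda\rtimes P,A)$ lifting $\bar e$. The isomorphism \eqref{eq:GH} becomes multiplication by an invariant unit $f\in A$. Every other ingredient of $v_p^Mb^Je$ is pulled back from the closed point of $\Spf R_0$, where $v_p$ is nonzero. So
\[
v_p^Mb^Je=(f\hat e)|_{A/I_p}\cdot\pr^*\beta
\]
for a class $\beta\in H^{2J}(P,\omega^\nu/\mm_0)$, and $\beta\neq0$ by Lemma \ref{lem:finite}(2).

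Connecting homomorphisms are linear over $H^*(\Lambda\rtimes P,A)$ up to sign, and they commute with $\pr^*$. Hence $\alpha_A=\pm f\hat e\cdot\pr^*\delta_0(\beta)$. Modulo $I_p$ this is $\pm f\bar e\cdot\kappa$, where $\kappa\in H^{2J+p-1}(P,\FF_q)$ is the restriction of $\delta_0(\beta)$ to the closed point. By Lemma \ref{lem:finite}(3), $\kappa\neq0$.

By Proposition \ref{prop:theta}(2), $\Theta$ sends the reduction of $\alpha_A$ to a unit multiple of
\[
c^m\kappa\in H^{2J+p-1}(P,\FF_q)\otimes_{\FF_q}\cO/t .
\]
This is nonzero because $c^m\notin(t)$. If $\alpha$ came from $H^*(\oS,\FF)$, then by Proposition \ref{prop:compare} the class $\alpha_A$ would come from $H^*(\Lambda\rtimes P,\cO)$. By Proposition \ref{prop:theta}(1), $\Theta$ would then kill it.
\end{proof}

\begin{thm}\label{thm:main}
Let $p$ be any prime and let $n>p$ be a multiple of $p$. Then
\[
H^s(\GG_n,\FF_{p^n})\longrightarrow H^s(\GG_n,E_0/p)
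\]
fails to be surjective for some $s\leq(p-1)(n-p+1)+2(p+p^2+\cdots+p^{p-1})$, and $H^*(\GG_n,\WW)\to H^*(\GG_n,E_0)$ is not an isomorphism.
\end{thm}

\begin{proof}
By Proposition \ref{prop:detect}, the component of $\alpha$ in $H^*(\oS,\mm)$ is nonzero. Its degree is $(p-1)(n-p+1)+2J$, and $J\leq p+p^2+\cdots+p^{p-1}$. Now apply Lemma \ref{lem:reduce}.
\end{proof}

\begin{rem}
The class $\alpha$ can also be formed when $n=p$, but then $m=0$ and part (1) of Proposition \ref{prop:theta} is false. So the argument says nothing at $n=p$, in agreement with the theorem of \cite{BGH} that the conjecture holds at $n=p=2$.
\end{rem}

\end{document}
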